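\documentclass{amsart}
\title{The Baum--Connes conjecture with coefficients as a K\"unneth formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,url}
\usepackage{enumitem}
\setenumerate{label=(\roman*),itemsep=3pt,topsep=3pt}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ob}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
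\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\begin{document}

\begin{abstract}
If a group satisfies the Baum--Connes conjecture with coefficients, then its reduced $C^*$-algebra satisfies the K\"unneth formula. We prove a converse in higher rank. The conjecture with arbitrary coefficients holds for $\SL_3(\Z)$ if and only if $C^*_r(\SL_3(\Z))$ satisfies the K\"unneth formula. It holds for all almost connected groups if and only if the reduced $C^*$-algebras of cocompact lattices in complex semisimple groups satisfy that formula. In particular, a counterexample among the discrete subgroups of connected Lie groups would produce an exact $C^*$-algebra violating the K\"unneth formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. It satisfies the \emph{Baum--Connes conjecture with coefficients} if the assembly map
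\[\mu: K_*^{\mathrm{top}}(G,E)\to K_*(E\rtimes_r G)\]
of \cite{BCH} is bijective for every separable $G$-$C^*$-algebra $E$. The left hand side is built from the compact subgroups of $G$. For discrete groups, Davis and L\"uck \cite{DL} and Meyer and Nest \cite{MN} made this precise in two different ways, and Kranz \cite{Kranz} showed that both lead to the same map. The question that remains is for which groups this map is bijective.

The conjecture fails in general, both with coefficients \cite{HLS} and, according to recent preprints, without them \cite{OAI1,OAI2,Yu}. These counterexamples are built from expanders inside Cayley graphs. For exact groups the problem is open. The conjecture with coefficients is known for groups with the Haagerup property \cite{HK} and for hyperbolic groups \cite{Laf12}. Without coefficients it is known for almost connected groups \cite{CEN} and for cocompact lattices in $\SL_3$ over a local field \cite{Laf02}. It is open for $\SL_3(\Z)$, and with coefficients it is open for $\SL_3(\R)$. Lafforgue showed that his strong property (T) prevents the known methods from settling the latter case \cite{Laf08,Laf10}.

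We show that in these cases the conjecture is equivalent to a statement in which no group action occurs. A separable $C^*$-algebra $R$ satisfies the \emph{K\"unneth formula} if for every separable $C^*$-algebra $B$ the external product fits into an exact sequence
\[0\to K_*(B)\otimes K_*(R)\to K_*(B\otimes R)\to \Tor(K_*(B),K_*(R))\to 0,\]
where $B\otimes R$ is the minimal tensor product. One implication is due to Chabert, Echterhoff and Oyono-Oyono:

\begin{thm}[{\cite{CEO}}]\label{ceo}
If the assembly map of $G$ is bijective for all coefficient algebras with trivial action, then $C^*_r(G)$ satisfies the K\"unneth formula.
\end{thm}

Our first result is a converse for discrete subgroups of $\SL_3$, such as $\SL_3(\Z)$. It is a special case of Theorem \ref{discrete}.

\begin{thm}\label{sl3}
Let $F$ be a local field and $\Gamma\subseteq \SL_3(F)$ a discrete subgroup without nontrivial scalar matrices. The following are equivalent.
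\begin{enumerate}
\item $\Gamma$ satisfies the Baum--Connes conjecture with coefficients.
\item The assembly map of $\Gamma$ is bijective for all coefficient algebras with trivial action.
\item $C^*_r(\Gamma)$ satisfies the K\"unneth formula.
\end{enumerate}
\end{thm}

Condition (iii) only depends on the $KK$-equivalence class of $C^*_r(\Gamma)$, and the conjecture without coefficients is not assumed in it. Our main result concerns all ranks at once.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item Every second countable almost connected group, and hence every closed subgroup of such a group, satisfies the Baum--Connes conjecture with coefficients.
\item For every complex semisimple Lie algebra $\g$ and every cocompact lattice $\Gamma\subseteq\Aut(\g)$, the algebra $C^*_r(\Gamma)$ satisfies the K\"unneth formula.
\end{enumerate}
\end{thm}

Only one explicit lattice is needed for each $\g$. Since the algebras in (ii) are exact, we obtain:

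\begin{cor}
If all separable exact $C^*$-algebras satisfy the K\"unneth formula, then the Baum--Connes conjecture with coefficients holds for all second countable almost connected groups and for $\SL_n(\Z)$ for every $n$.
\end{cor}

These are equivalences, and they do not decide the conjecture for any of the groups in question. We do not know whether there is an exact $C^*$-algebra that violates the K\"unneth formula.

Let us sketch the proofs. Meyer--Nest theory provides a group $\Ob(E)$ which vanishes exactly when $\mu$ is bijective. A discrete group $\Gamma$ acts by conjugation on a suitable subalgebra $\U$ of its uniform Roe algebra. Apart from the rank one projection at the neutral element, this algebra is controlled by parabolic subgroups. It follows that the map
\[\Ob(E)\to\Ob(E\otimes \U^{\otimes n}),\quad x\mapsto x\otimes 1,\]
is bijective for every $n$. On the other hand, this map factors through the $n$-fold dual coaction. The K\"unneth formula breaks the image of $x$ into products of $n$ projections. On each such product there are $n$ independent copies of an amenable $\Gamma$-space. Their average is multiplicative up to an error of order $1/n$, which forces $x\otimes 1=0$ for large $n$. To pass from a lattice $\Gamma$ to the ambient group $G$, we use the same averaging with pseudodifferential operators on $G/\Gamma$ in place of $\U$. Theorem \ref{main} then follows by induction on the dimension.

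Several ingredients have precedents. The left and right regular representations modulo compact operators were studied by Akemann and Ostrand \cite{AO}, and Skandalis \cite{Ska} used them to show that the universal coefficient theorem fails for certain reduced group $C^*$-algebras. Our boundary condition is related to proper proximality \cite{BIP}. The use of spaces of probability measures goes back to Higson \cite{Hig}, the use of Rosenlicht quotients to \cite{CEN}, and the analysis of measures on projective spaces to Furstenberg \cite{Fur} and Zimmer \cite{Zim}.

\subsection*{Outline of the paper}
Section \ref{mn} introduces the obstruction groups and their permanence properties. Section \ref{lln} contains the averaging argument. In Section \ref{disc} we treat discrete groups and prove Theorem \ref{sl3}. Section \ref{alg} prepares the induction, and in Section \ref{conn} we prove Theorem \ref{main}.

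\subsection*{Notation}
Coefficient algebras are separable, group actions on them are continuous, and $\otimes$ is the minimal tensor product. We write $M(A)$ for the multiplier algebra, $\Kc$ for the compact operators, and ucp for unital completely positive. Spaces are second countable, locally compact and Hausdorff. If $Y$ is compact, $\Prob(Y)$ is its space of probability measures with the weak-$*$ topology. The projective space of a complex vector space $V$ is $\PP(V)$.

\section{Meyer--Nest theory}\label{mn}

In this section and the next, $G$ is a second countable, locally compact, exact group. Almost connected groups, the groups $\SL_3(F)$, and their closed subgroups are exact \cite{KW}.

\begin{thm}[{\cite[Sec.~5, 6, 9, 10]{MN}}]
There is a morphism $\mathsf P\to\C$ in $KK^G$ such that the assembly map with coefficients in $E$ is isomorphic to
\[K_*((\mathsf P\otimes E)\rtimes_rG)\to K_*(E\rtimes_rG).\]
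The algebra $\mathsf P$ lies in the localizing subcategory generated by the algebras $C_0(G/L)$ with $L$ compact. The restriction of $\mathsf P\to \C$ to a closed subgroup is the corresponding morphism for that subgroup.
\end{thm}

Let $\mathsf N$ be a cone of $\mathsf P\to\C$. Every equivariant Kasparov class is represented by an extension after suspension and stabilization. The algebras that are $KK^G$-equivalent to nuclear ones therefore form a localizing subcategory, and we choose $\mathsf N$ nuclear. Put
\[\Ob(E)=\Ob_G(E):=K_*((\mathsf N\otimes E)\rtimes_rG).\]
The assembly map for $E$ is bijective if and only if $\Ob(E)=0$. The functor $\Ob$ is defined on $KK^G$ and commutes with direct sums and with closures of increasing unions of ideals. Since $\mathsf N$ is nuclear and $G$ is exact, \emph{every} short exact sequence of $G$-$C^*$-algebras gives a six-term exact sequence for $\Ob$. Green's imprimitivity theorem gives $\Ob_G(\Ind_H^GE)\cong\Ob_H(E)$ for closed subgroups $H$.

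If $p$ is an invariant projection in a $G$-$C^*$-algebra $D$ and $x\in\Ob(E)$, we write $x\otimes p\in \Ob(E\otimes D)$ for the image of $x$ under $a\mapsto a\otimes p$. This is additive on orthogonal projections.

\begin{defn}
Let $Y$ be a $G$-space. We say that $G$ \emph{satisfies BC over $Y$} if $\Ob(E)=0$ for every $G$-$C_0(Y)$-algebra $E$. We say that $G$ \emph{satisfies BC} if this holds for $Y$ a point, that is, if $G$ satisfies the conjecture with coefficients.
\end{defn}

We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item $G$ satisfies BC over $G/H$ if and only if the closed subgroup $H$ satisfies BC. In particular, BC passes to closed subgroups \cite{CE}.
\item Groups with the Haagerup property satisfy BC \cite{HK}. If $H\subseteq G$ is a closed amenable normal subgroup and $G/H$ satisfies BC, then so does $G$ \cite{HK,CEO}.
\item $G$ satisfies BC over every proper $G$-space \cite{CEM}.
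\item If $G$ is discrete, it satisfies BC over every amenable $G$-space \cite{Tu,CEO03}.
\end{enumerate}
\end{thm}

\begin{lem}\label{perm}
Let $Y$ be a $G$-space.
\begin{enumerate}
\item If $G$ satisfies BC over $Y$, then so does every closed subgroup, and $G$ satisfies BC over every space with a continuous equivariant map to $Y$.
\item If $G$ satisfies BC over an open invariant subset of $Y$ and over its complement, then it satisfies BC over $Y$.
\item Suppose that every nonempty closed invariant subset of $Y$ has a nonempty relatively open invariant subset over which $G$ satisfies BC. Then $G$ satisfies BC over $Y$.
\item If $\pi:Y\to\R^m$ is continuous and invariant and $G$ satisfies BC over every fiber of $\pi$, then it satisfies BC over $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
The second claim of (i) is clear. The first follows from it by induction of algebras, using the map $G\times_HY\to Y$. Part (ii) is the six-term sequence. For (iii), the open invariant subsets over which $G$ satisfies BC are closed under unions of chains. A maximal one equals $Y$ by (ii).

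For (iv), we may assume $m=1$ by induction, and we identify $\R$ with $(0,1)$. Let $E$ be a $G$-$C_0(Y)$-algebra. For a closed interval $J\subseteq[0,1]$, let $E(J)$ be the quotient of $E$ supported on $\pi^{-1}(J)$. We have $\Ob(E(\{t\}))=0$ for all $t$. If $J$ is cut into two halves $J_1,J_2$, the six-term sequences therefore give $\Ob(E(J))\cong\Ob(E(J_1))\oplus\Ob(E(J_2))$. So a nonzero element of $\Ob(E)$ stays nonzero on a sequence of intervals $J_k$ decreasing to a point $t$. But exactness and continuity give $\varinjlim\Ob(E(J_k))=\Ob(E(\{t\}))=0$.
\end{proof}

\section{A law of large numbers}\label{lln}

In this section, we fix a compact metrizable $G$-space $Y$. An equivariant $*$-homomorphism $C(Y)\to D$ can be used to kill obstruction classes. We show that completely positive maps suffice after passing to high tensor powers.

\begin{defn}
A unital $G$-$C^*$-algebra $D$ has \emph{property $(M_Y)$} if for every compact $L\subseteq G$, every finite $S\subseteq C(Y)$ and every $\varepsilon>0$ there is a ucp map $\varphi:C(Y)\to D$ with
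\[\|g\cdot\varphi(a)-\varphi(g\cdot a)\|<\varepsilon,\quad g\in L,\ a\in S.\]
\end{defn}

\begin{lem}\label{glue}
Let $I$ be an invariant ideal in a unital $G$-$C^*$-algebra $D$. If $D/I$ has property $(M_Y)$ and there is an equivariant ucp map $\varphi_I:C(Y)\to M(I)$, then $D$ has property $(M_Y)$.
\end{lem}

\begin{proof}
Given $L,S,\varepsilon$, choose a corresponding map into $D/I$ and lift it to a ucp map $\psi:C(Y)\to D$ by the Choi--Effros theorem. Let $(u_k)$ be an approximate unit of $I$ with $\|g\cdot u_k-u_k\|\to0$ uniformly on $L$ \cite[Lem.~1.4]{Kas}. The maps
\[\varphi_k(a):=u_k^{1/2}\varphi_I(a)u_k^{1/2}+(1-u_k)^{1/2}\psi(a)(1-u_k)^{1/2}\]
are ucp with values in $D$. Up to an error which tends to zero uniformly on $L$, the element $g\cdot\varphi_k(a)-\varphi_k(g\cdot a)$ equals
\[(1-u_k)^{1/2}\big(g\cdot\psi(a)-\psi(g\cdot a)\big)(1-u_k)^{1/2}.\]
The middle factor ranges over a compact set of elements whose images in $D/I$ have norm less than $\varepsilon$. So $\varphi_k$ has the required property for large $k$.
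\end{proof}

\begin{thm}\label{sampling}
Suppose that $G$ satisfies BC over $\Prob(Y)$, and let $x\in\Ob(E)$. Then there is $n_0$ such that
\[x\otimes1=0\quad\text{in }\Ob(E\otimes D_1\otimes\dots\otimes D_n)\]
whenever $n\geq n_0$ and $D_1,\dots,D_n$ are unital $G$-$C^*$-algebras with property $(M_Y)$.
\end{thm}

It is important that $n_0$ does not depend on the algebras $D_i$.

\begin{proof}
Otherwise there are $n_k\to\infty$ and algebras $D^{(k)}=D_{k,1}\otimes\dots\otimes D_{k,n_k}$ of this form with $x\otimes1\neq0$ in $\Ob(E\otimes D^{(k)})$. Choose ucp maps $\varphi_{k,i}:C(Y)\to D_{k,i}$ such that
\[\max_i\,\sup_{g\in L}\|g\cdot\varphi_{k,i}(a)-\varphi_{k,i}(g\cdot a)\|\to0\quad(k\to\infty)\]
for all $a\in C(Y)$ and all compact $L\subseteq G$. The map $(y_i)_i\mapsto \frac1{n_k}\sum_i\delta_{y_i}$ from $Y^{n_k}$ to $\Prob(Y)$ induces the first arrow in
\[\psi_k:C(\Prob(Y))\to C(Y)^{\otimes n_k}\xrightarrow{\otimes_i\varphi_{k,i}}D^{(k)}.\]
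For a real function $a\in C(Y)$, put $\hat a(\nu):=\int a\,d\nu$. Then $\psi_k(\hat a)=\frac1{n_k}\sum_i\varphi_{k,i}(a)$, where the $i$-th summand sits in the $i$-th tensor factor. The mixed terms cancel in
\[0\leq\psi_k(\hat a^2)-\psi_k(\hat a)^2=\frac1{n_k^2}\sum_i\big(\varphi_{k,i}(a^2)-\varphi_{k,i}(a)^2\big)\leq\frac{\|a\|^2}{n_k}.\]
Thus $\hat a$ lies in the multiplicative domain of the induced map into $\prod_k D^{(k)}/\bigoplus_k D^{(k)}$. The functions $\hat a$ generate $C(\Prob(Y))$, so $(\psi_k)$ is asymptotically multiplicative. It is asymptotically equivariant, uniformly on compact subsets of $G$, on the functions $\hat a$ and hence on all of $C(\Prob(Y))$. It follows that
\[\mathcal P:=\Big\{(b,(d_k))\in C(\Prob(Y))\oplus\prod_kD^{(k)}\ \Big|\ \|d_k-\psi_k(b)\|\to0\Big\}\]
is a separable unital $C^*$-algebra with a continuous $G$-action. The sequence
\[0\to\bigoplus_kD^{(k)}\to\mathcal P\to C(\Prob(Y))\to0\]
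has a completely positive section, so it remains exact after tensoring with $E$. Since $\Ob(E\otimes C(\Prob(Y)))=0$, the class $x\otimes1\in\Ob(E\otimes\mathcal P)$ comes from $\bigoplus_k\Ob(E\otimes D^{(k)})$. Its image under the evaluation $\mathcal P\to D^{(k)}$ therefore vanishes for large $k$. This image is $x\otimes 1$, a contradiction.
\end{proof}

\section{Discrete groups}\label{disc}

In this section, $\Gamma$ is a countable exact group.

\begin{defn}
A compact metrizable $\Gamma$-space $Y$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item $\Gamma$ satisfies BC over $Y$.
\item There is $y_0\in Y$ such that $h\mapsto a(hgy_0)-a(hy_0)$ belongs to $c_0(\Gamma)$ for all $a\in C(Y)$ and $g\in\Gamma$.
\item The centralizer of every nontrivial element of $\Gamma$ fixes a point of $Y$.
\end{enumerate}
\end{defn}

\begin{thm}\label{discrete}
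If $\Gamma$ has an admissible space, then the three conditions of Theorem \ref{sl3} are equivalent for $\Gamma$.
\end{thm}

We prove this after two lemmas. Fix an admissible space $Y$. By exactness, there is a compact metrizable amenable $\Gamma$-space $Y_1$ \cite{Oz}. The space $\Prob(Y_1)$ is amenable as well \cite{Hig}, so $\Gamma$ satisfies BC over it.

Let $\lambda$ and $\rho$ be the left and right regular representations on $\ell^2(\Gamma)$. Let $e$ be the projection onto $\C\delta_1$ and put $f:=1-e$. We use three $*$-homomorphisms into $\ell^\infty(\Gamma)$. The first two,
\[\sigma:C(Y)\to\ell^\infty(\Gamma),\qquad\sigma_1:C(Y_1)\to\ell^\infty(\Gamma),\]
are induced by the orbit maps of $y_0$ and of any point of $Y_1$. They are equivariant for left translations. By (A3), there is a map $\Gamma\setminus\{1\}\to Y$ which is equivariant for conjugation. It induces the third one, $\kappa:C(Y)\to\ell^\infty(\Gamma)$, with $\kappa(1)=f$.

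Let $\U$ be the $C^*$-algebra generated by $\Kc(\ell^2(\Gamma))$, by $\rho(\Gamma)$, and by the left translates of the images of $\sigma$, $\sigma_1$ and $\kappa$. It is separable and unital. We write $\U_\lambda$ for $\U$ with the action $\Ad\lambda_g$, and $\U_c$ for $\U$ with the action $\Ad(\lambda_g\rho_g)$. The subalgebra $R:=C^*(\rho(\Gamma))\cong C^*_r(\Gamma)$ is fixed pointwise in $\U_\lambda$.

\begin{lem}\label{unit}
For every $\Gamma$-$C^*$-algebra $E$ and every $n$, the map
\[\Ob(E)\to\Ob(E\otimes\U_c^{\otimes n}),\quad x\mapsto x\otimes1,\]
is bijective.
\end{lem}

\begin{proof}
By induction we may assume $n=1$. By (A2), the image of $\sigma$ commutes with $\rho(\Gamma)$ modulo $\Kc$. It is therefore central in $\U$ modulo $\Kc$, and $\sigma$ is equivariant modulo $\Kc$ as a map into $\U_c$. Thus $(E\otimes\U_c)/(E\otimes\Kc)$ is a $\Gamma$-$C(Y)$-algebra. By (A1) and the six-term sequence, $\Ob(E\otimes\Kc)\to\Ob(E\otimes\U_c)$ is bijective. The representation $\lambda\rho$ fixes $\delta_1$, so the map $E\to E\otimes\Kc$ given by $a\mapsto a\otimes e$ is a $KK^\Gamma$-equivalence. Hence $x\mapsto x\otimes e$ is a bijection onto $\Ob(E\otimes\U_c)$.

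The map $a\mapsto a\otimes f$ factors through $E\otimes C(Y)$ by means of $\kappa$. So $x\otimes f=0$ by (A1), and $x\otimes1=x\otimes e$.
\end{proof}

Let $Z,Z'$ be finite polyhedra. For $w\in K_*(B\otimes C(Z))$, $z\in K_*(C(Z')\otimes R)$ and $\theta\in KK_*(C(Z\times Z'),\C)$, we denote by $(w\times z)/\theta\in K_*(B\otimes R)$ the image of the external product under $\id_B\otimes\theta\otimes\id_R$. The same notation is used for more factors. The polyhedra serve to absorb the $\Tor$ term of the K\"unneth formula.

\begin{lem}\label{decompose}
Suppose that $R$ satisfies the K\"unneth formula. Then for every separable $B$, every element of $K_*(B\otimes R)$ has the form $(w\times z)/\theta$ with $z$ of degree zero.
\end{lem}

\begin{proof}
By \cite{RS}, there are a separable commutative algebra $C_0(T)$ and a class $\phi\in KK(C_0(T),R)$ inducing an isomorphism on $K$-theory. The algebras satisfying the K\"unneth formula form a triangulated subcategory of $KK$ which contains the commutative algebras \cite{CEO}. The cone of $\phi$ therefore satisfies the K\"unneth formula and has trivial $K$-theory. Hence $\id_B\otimes\phi$ is an isomorphism on $K$-theory.

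In $KK$, the algebra $C_0(T)$ is a direct summand of $C(T^+)$, and the one-point compactification $T^+$ is an inverse limit of finite polyhedra. So the given element is $(\id_B\otimes\phi')_*(w)$ for a finite polyhedron $Z$, a class $w\in K_*(B\otimes C(Z))$ and a class $\phi'\in KK(C(Z),R)$.

By Spanier--Whitehead duality (see \cite{KS}), there are a finite polyhedron $Z'$ and classes $\eta\in K_0(C(Z')\otimes C(Z))$ and $\theta\in KK(C(Z)\otimes C(Z'),\C)$ such that $(\theta\otimes\id)\circ(\id\otimes\eta)$ is the identity of $C(Z)$. Now take $z:=(\id\otimes\phi')_*(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) is Theorem \ref{ceo}. Assume (iii), and let $x\in\Ob(E)=K_*(B)$, where $B:=(\mathsf N\otimes E)\rtimes_r\Gamma$.

The actions on $\U_c$ and $\U_\lambda$ are exterior equivalent by the cocycle $\rho$. This gives an isomorphism
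\[(\mathsf N\otimes E\otimes\U_c^{\otimes n})\rtimes_r\Gamma\cong(\mathsf N\otimes E\otimes\U_\lambda^{\otimes n})\rtimes_r\Gamma,\quad u_g\mapsto\rho_g^{\otimes n}u_g.\]
It identifies the map of Lemma \ref{unit} with the map induced by the composition
\[B\xrightarrow{\delta_n}B\otimes R^{\otimes n}=(\mathsf N\otimes E\otimes R^{\otimes n})\rtimes_r\Gamma\xrightarrow{j}(\mathsf N\otimes E\otimes\U_\lambda^{\otimes n})\rtimes_r\Gamma.\]
Here $\delta_n(au_g)=au_g\otimes\rho_g^{\otimes n}$, and $j$ is induced by the inclusion $R\subseteq \U_\lambda$. It thus suffices to show that $j_*\delta_{n*}(x)=0$ for some $n$.

By Lemma \ref{decompose}, we can write $\delta_{1*}(x)=(w\times z)/\theta$ with
\[w\in K_*(B\otimes C(Z_0))=\Ob(E\otimes C(Z_0)),\qquad z\in K_0(C(Z')\otimes R).\]
Let $n$ be the number $n_0$ which Theorem \ref{sampling} provides for $w$ and the space $Y_1$. By Fell absorption, there is a $*$-homomorphism $\Delta_n:R\to R^{\otimes n}$ with $\Delta_n(\rho_g)=\rho_g^{\otimes n}$, and $\delta_n=(\id\otimes\Delta_n)\circ\delta_1$. Therefore
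\[\delta_{n*}(x)=\big(w\times(\id\otimes\Delta_n)_*z\big)/\theta.\]
Apply Lemma \ref{decompose} to $(\id\otimes\Delta_n)_*z$ successively $n$ times, once for each factor $R$. What remains at the end is a $K$-theory class of a finite polyhedron. Combining it with all the $K$-homology classes that occur, we obtain
\[\delta_{n*}(x)=(w\times z_1\times\dots\times z_n)/\theta'\]
with $z_i\in K_0(C(Z_i)\otimes R)$ and $\theta'\in KK_*(C(Z_0\times\dots\times Z_n),\C)$. The class $w$ is the same as before.

The operation $/\theta'$ commutes with $j_*$, and each $z_i$ is a difference of classes of projections. So it is enough to show that
\[w\otimes p_1\otimes\dots\otimes p_n=0\quad\text{in }\Ob\Big(E\otimes C(Z_0)\otimes\bigotimes_{i=1}^nM_{m_i}(C(Z_i)\otimes\U_\lambda)\Big)\]
for all nonzero projections $p_i\in M_{m_i}(C(Z_i)\otimes R)$. These projections are invariant. Each corner $D_i:=p_iM_{m_i}(C(Z_i)\otimes\U_\lambda)p_i$ receives the equivariant ucp map $a\mapsto p_i\sigma_1(a)p_i$ from $C(Y_1)$, and so has property $(M_{Y_1})$. The class in question is the image of $w\otimes1\in\Ob(E\otimes C(Z_0)\otimes D_1\otimes\dots\otimes D_n)$, which vanishes by the choice of $n$.
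\end{proof}

\begin{proof}[Proof of Theorem \ref{sl3}]
Let $X$ be the symmetric space or the Bruhat--Tits building of $G=\SL_3(F)$, and let $\bar X=X\cup\partial X$ be its visual compactification. We show that $\bar X$ is admissible for $\Gamma$.

The boundary $\partial X$ is the union of a closed set $G/Q_1\sqcup G/Q_2$ and an open set $G/Q_0\times(0,1)$, where $Q_0,Q_1,Q_2$ are the standard proper parabolic subgroups. Each $Q_i$ is amenable or is an extension of $\PGL_2(F)$ by an amenable group. Since $\PGL_2(F)$ has the Haagerup property, each $Q_i$ satisfies BC. The action on $X$ is proper, so (A1) follows from Theorem \ref{known} and Lemma \ref{perm}.

Condition (A2) holds for every $y_0\in X$, because the points $hgy_0$ and $hy_0$ leave every compact subset of $X$ while staying at constant distance from each other.

For (A3), let $1\neq h\in\Gamma$. If $h$ has an eigenvalue in $F$, the eigenspace is a proper subspace preserved by the centralizer of $h$. This centralizer then fixes a point of $\partial X$. Otherwise $F[h]$ is a cubic field. The centralizer of $h$ in $G$ is then its compact group of elements of norm one, which fixes a point of $X$.
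\end{proof}

\section{Actions of semisimple groups}\label{alg}

Let $\g=\g_1\oplus\dots\oplus\g_r$ be a nonzero complex semisimple Lie algebra with simple ideals $\g_i$. Put $G:=\Aut(\g)$, and let $G^0=G_1\times\dots\times G_r$ be its identity component. Throughout this section we make the following assumption, which will be our induction hypothesis.
\begin{enumerate}[label=(S)]
\item Every complex linear algebraic group of dimension less than $\dim G$, connected or not, satisfies BC.
\end{enumerate}

\begin{lem}\label{variety}
$G$ satisfies BC over every complex $G$-variety $W$ without $G^0$-fixed points.
\end{lem}

\begin{proof}
By Noetherian induction and Lemma \ref{perm}(ii), it suffices to prove BC over some nonempty invariant Zariski open subset. By Rosenlicht's theorem \cite{Ros}, there is such a subset $W_0$ with a geometric quotient, and after shrinking $W_0$ the quotient is affine. We get an invariant continuous map $W_0\to\C^m$ whose nonempty fibers are orbits. The stabilizers are algebraic subgroups of smaller dimension. Now apply (S), Theorem \ref{known}(i) and Lemma \ref{perm}(iv).
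\end{proof}

\begin{lem}\label{admissible}
Every discrete subgroup $\Gamma\subseteq G$ has an admissible space.
\end{lem}

\begin{proof}
Let $\bar X=X\cup\partial X$ be the visual compactification of the symmetric space of $G$. The stabilizer in $G^0$ of a point of $\partial X$ is a proper parabolic subgroup. Sorting points by the number of simple roots in the type of this subgroup gives a finite filtration of $\partial X$ by closed invariant sets. Each stratum maps continuously and equivariantly to a finite disjoint union of flag varieties without $G^0$-fixed points. So $G$, and hence $\Gamma$, satisfies BC over $\bar X$. Condition (A2) holds for $y_0\in X$ as before.

Let $Y'\subseteq\PP(\End\g)$ be the closure of the set of lines $[h-1]$ with $1\neq h\in\Gamma$. It is invariant under conjugation by $\Gamma$, and the centralizer of $h$ fixes $[h-1]$. We claim that $Y'$ contains no $G^0$-fixed point. Such a point is spanned by an operator which is scalar on each $\g_i$. If $h-1$ is of this form, then $h$ centralizes $G^0$, so $h=1$. Every other point of $Y'$ is spanned by a limit $T=\lim h_k/\|h_k\|$ with $\|h_k\|\to\infty$. Then
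\[[Tu,Tv]=\lim h_k[u,v]/\|h_k\|^2=0,\quad u,v\in\g,\]
so the image of $T$ is abelian and contains no $\g_i$. This proves the claim.

By Lemma \ref{variety} and Lemma \ref{perm}(i), $\Gamma$ satisfies BC over $Y'$. Thus $\bar X\sqcup Y'$ is admissible.
\end{proof}

We now put $Y_\g:=\PP(\g_1)\sqcup\dots\sqcup\PP(\g_r)$.

\begin{prop}\label{prob}
$G$ satisfies BC over $\Prob(Y_\g)$.
\end{prop}

\begin{proof}
Let $\Gr_d$ be the variety of $d$-dimensional proper subspaces $V$ of the ideals $\g_i$, where $d\geq1$. We abbreviate $\nu(\PP(V))$ to $\nu(V)$. The mass $\nu(\PP(V_1)\cup\dots\cup\PP(V_l))$ is jointly upper semicontinuous in the measure $\nu$ and in $V_1,\dots,V_l\in\Gr_d$. Its maximum $s_{d,l}(\nu)$ over all $l$-tuples is therefore upper semicontinuous in $\nu$.

We verify the hypothesis of Lemma \ref{perm}(iii). Let $Z\subseteq\Prob(Y_\g)$ be nonempty, closed and invariant. By Baire's theorem, there is $\nu_0\in Z$ at which all functions $s_{d,l}|_Z$ are continuous.

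\emph{Case 1: $\nu_0(V)=0$ for all proper subspaces $V$ of the $\g_i$.} Put $I:=\{i\mid\nu_0(\g_i)>0\}$ and choose $0<c<\min_{i\in I}\nu_0(\g_i)$. Let $U$ consist of those $\nu\in Z$ for which all proper subspaces have mass less than $c/2$, no $\g_i$ has mass $c$, and $\{i\mid\nu(\g_i)>c\}$ is a $G$-translate of $I$. This is a relatively open invariant set containing $\nu_0$. Let $U_I\subseteq U$ be the part where this set of indices equals $I$. Then $U=G\times_{G_I}U_I$, where $G_I=\Aut(\g_I)\times\Aut(\g_{I^c})$ and $\g_I:=\bigoplus_{i\in I}\g_i$.

Restriction of measures maps $U_I$ to the space $M$ of measures of total mass at most one on $\bigsqcup_{i\in I}\PP(\g_i)$ which give mass greater than $c$ to each $\g_i$ and less than $c/2$ to each proper subspace. The group $\Aut(\g_I)$ acts properly on $M$. Indeed, suppose that $\nu_k\to\nu$ and $g_k\nu_k\to\nu'$ in $M$, with $g_k\in\prod_{i\in I}G_i$ unbounded on some $\g_i$. After passing to a subsequence, the normalized restrictions of $g_k$ to $\g_i$ converge to a nonzero singular operator $T$. The convergence is locally uniform on $\PP(\g_i)\setminus\PP(\ker T)$. Hence
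\[\nu'(\im T)\geq\nu(\g_i)-\nu(\ker T)>c/2,\]
which is impossible.

Consequently $M$ maps equivariantly to $\Aut(\g_I)/L$, where $L$ is a maximal compact subgroup \cite{Abels}. So $U$ maps to $G/(L\times\Aut(\g_{I^c}))$. The group $L\times\Aut(\g_{I^c})$ satisfies BC by (S) and Theorem \ref{known}(ii). Thus $G$ satisfies BC over $U$.

\emph{Case 2: some proper subspace has positive $\nu_0$-mass.} Let $d$ be minimal with $a:=s_{d,1}(\nu_0)>0$. Distinct elements of $\Gr_d$ meet in $\nu_0$-null sets, so only finitely many of them have mass greater than $a/2$. Let $V_1,\dots,V_l$ be those of mass $a$. Then $s_{d,l}(\nu_0)=la$. Choose $b\in(a/2,a)$ greater than the mass of every other element of $\Gr_d$, and put
\[H(\nu):=\{V\in\Gr_d\mid\nu(V)\geq b\}.\]
Let $\nu_k\to\nu_0$ in $Z$. We make three observations.
\begin{enumerate}
\item Every limit of elements of $H(\nu_k)$ is one of $V_1,\dots,V_l$, by semicontinuity.
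\item Two distinct elements of $H(\nu_k)$ cannot converge to the same $V_i$. The mass of their intersection tends to zero by the minimality of $d$, so this would give $\nu_0(V_i)\geq2b>a$.
\item $H(\nu_k)$ has at least $l$ elements for large $k$, because $s_{d,l}(\nu_k)\to la$ and $\limsup s_{d,1}(\nu_k)\leq a$.
\end{enumerate}
Fix disjoint closed neighborhoods of $V_1,\dots,V_l$. For all $\nu$ in some open neighborhood $U_0$ of $\nu_0$ in $Z$, the set $H(\nu)$ then consists of exactly one point from each of them. Since $H$ has closed graph, it defines a continuous map $U_0\to\Sym^l(\Gr_d)$. By equivariance, it defines a continuous equivariant map on $U:=G\cdot U_0$. The variety $\Sym^l(\Gr_d)$ has no $G^0$-fixed point because the $\g_i$ are simple. By Lemma \ref{variety}, $G$ satisfies BC over $U$.
\end{proof}

\section{Almost connected groups}\label{conn}

In this section we pass from a lattice to the ambient group and finish the proof of Theorem \ref{main}. We keep the notation $\g$, $G$ and $Y_\g$.

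We first specify the lattice. Choose a Chevalley basis $(h_j,e_\alpha)$ of $\g$. The elements $\mathrm ih_j$, $e_\alpha-e_{-\alpha}$ and $\mathrm i(e_\alpha+e_{-\alpha})$ span a $\Z$-form $\mathfrak u_\Z$ of the compact real form $\mathfrak u$. Let $\Gamma_\g$ be the automorphism group of the Lie algebra $\mathfrak u_\Z\otimes\Z[\sqrt[3]2]$ over $\Z[\sqrt[3]2]$. The field $\mathbb Q(\sqrt[3]2)$ has one real and one complex place. So $\Gamma_\g$ is an arithmetic lattice in $\Aut(\mathfrak u)\times G$, and it is cocompact because $\Aut(\mathfrak u)$ is compact \cite{BHC}. We regard it as a cocompact lattice in $G$.

The diagram automorphisms preserve $\mathfrak u_\Z$, so $\Gamma_\g$ meets every component of $G$. It also contains a product $\Gamma_1\times\dots\times\Gamma_r$ of cocompact lattices $\Gamma_i\subseteq G_i$.

Let $\Omega:=G/\Gamma_\g$, a connected closed manifold with an invariant probability measure. Let $\mathcal H\subseteq L^2(\Omega)$ be the orthogonal complement of the constants.

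\begin{lem}\label{koopman}
For some $k$, there is a $G$-equivariant ucp map $C(Y_\g)\to\mathcal B(\mathcal H^{\otimes k})$.
\end{lem}

\begin{proof}
Let $\mathcal H_i\subseteq L^2(G_i/\Gamma_i)$ be the complement of the constants. It has no almost invariant vectors since $\Gamma_i$ is cocompact. By \cite{Cow}, a dense set of its vectors has matrix coefficients in $L^p(G_i)$ for some $p<\infty$. So there is $m$ such that for all $i$ and all $m'\geq m$, the representation $\mathcal H_i^{\otimes m'}$ is contained in a multiple of $L^2(G_i)$ (see \cite{CHH}). Put $k:=rm$.

The manifold $\Omega$ is a quotient of $\prod_iG_i/\Gamma_i$. Hence $\mathcal H^{\otimes k}$ embeds $G^0$-equivariantly into a finite sum of representations $\mathcal H_1^{\otimes k_1}\otimes\dots\otimes\mathcal H_r^{\otimes k_r}$ with $\sum k_i\geq k$. In each summand we have $k_i\geq m$ for some $i$. That summand embeds into $L^2(G_i)\otimes\mathcal H'$, where $G_i$ acts on the first factor and the other $G_j$ act on the second. An orbit map $G_i\to\PP(\g_i)$ gives a covariant representation of $C(Y_\g)$ on this space. Compressing to $\mathcal H^{\otimes k}$ yields a $G^0$-equivariant ucp map, and we average it over the finite group $G/G^0$.
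\end{proof}

\begin{prop}\label{lattice}
Assume (S). If $\Gamma_\g$ satisfies BC, then so does $G$.
\end{prop}

\begin{proof}
Let $\Psi$ be the norm closure of the classical pseudodifferential operators of order zero on $L^2(\Omega)$. The group $G$ acts on $\Psi$ by conjugation. This action is continuous, because the commutator of a vector field with an operator of order zero is bounded. The principal symbol gives an equivariant extension
\[0\to\Kc\to\Psi\to C(S^*\Omega)\to0\]
of nuclear algebras. Let $e\in\Kc$ be the projection onto the constants and put $f:=1-e$.

By assumption, $G$ satisfies BC over $\Omega$, and hence over $S^*\Omega$. As in Lemma \ref{unit}, it follows that $x\mapsto x\otimes e$ is a bijection $\Ob(E)\to\Ob(E\otimes\Psi)$ for every $E$. Moreover $x\otimes1=0$, because $1$ lies in $C(\Omega)\subseteq\Psi$. Thus $x\otimes f=-x\otimes e$, and $x\mapsto x\otimes f$ is bijective too. By iteration, the map
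\begin{equation}\label{fpower}
\Ob(E)\to\Ob(E\otimes\Psi^{\otimes n}),\quad x\mapsto x\otimes f^{\otimes n},
\end{equation}
is bijective for all $n$.

Put $D:=f\Psi f$. This is a unital extension of $C(S^*\Omega)$ by $\Kc(\mathcal H)$. We claim that $D^{\otimes k}$ has property $(M_{Y_\g})$ for $k$ as in Lemma \ref{koopman}. The algebra $D^{\otimes k}$ has a finite filtration by invariant ideals whose subquotients are $\Kc(\mathcal H^{\otimes k})$ and the algebras
\[\Kc(\mathcal H^{\otimes j})\otimes C(S^*\Omega)\otimes D^{\otimes(k-j-1)},\quad0\leq j<k.\]
The infinitesimal action and the real part of the Killing form identify every cotangent space of $\Omega$ with $\g$. This gives a continuous equivariant map $S^*\Omega\to\PP(\g)$. Let $S_t\subseteq S^*\Omega$ be the locally closed invariant set where the image $[\xi_1+\dots+\xi_r]$ has exactly $t$ nonzero components $\xi_i\in\g_i$. The formula $\frac1t\sum_{\xi_i\neq0}\delta_{[\xi_i]}$ defines a continuous equivariant map $S_t\to\Prob(Y_\g)$, and so an equivariant ucp map $C(Y_\g)\to C_b(S_t)$.

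Refine the filtration by the sets $S_t$. Together with Lemma \ref{koopman}, this gives an equivariant ucp map from $C(Y_\g)$ to the multiplier algebra of every subquotient. The top subquotient is unital, so the claim follows by repeated use of Lemma \ref{glue}.

Now let $x\in\Ob(E)$. By Proposition \ref{prob} and Theorem \ref{sampling}, we have $x\otimes1=0$ in $\Ob(E\otimes D^{\otimes kn})$ for large $n$. Therefore $x\otimes f^{\otimes kn}=0$, and $x=0$ by \eqref{fpower}.
\end{proof}

\begin{cor}\label{step}
Assume (S). Then $\Aut(\g)$ satisfies BC if and only if $C^*_r(\Gamma_\g)$ satisfies the K\"unneth formula.
\end{cor}

\begin{proof}
One direction follows from Theorems \ref{known}(i) and \ref{ceo}. For the other, $\Gamma_\g$ satisfies BC by Lemma \ref{admissible} and Theorem \ref{discrete}. Now apply Proposition \ref{lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
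The implication (i)$\Rightarrow$(ii) follows from Theorems \ref{known}(i) and \ref{ceo}. Assume that $C^*_r(\Gamma_\g)$ satisfies the K\"unneth formula for every $\g$. We show by induction on the dimension that every complex linear algebraic group $H$ satisfies BC. Let $\g$ be the quotient of the Lie algebra of $H$ by its radical. The homomorphism $H\to\Aut(\g)$ has virtually solvable kernel and open image. By Theorem \ref{known}, it suffices to treat $\Aut(\g)$, and we may assume $\g\neq0$. Since $\dim\Aut(\g)\leq\dim H$, condition (S) holds by induction, and Corollary \ref{step} applies.

Finally, the quotient of an almost connected group by its amenable radical is an open subgroup of $\Aut(\mathfrak h)$ for a real semisimple Lie algebra $\mathfrak h$. It is therefore a closed subgroup of $\Aut(\mathfrak h\otimes\C)$. Theorem \ref{known} gives (i).
\end{proof}

In the first open case, a single $C^*$-algebra decides the question.

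\begin{cor}
Let $\Gamma=\Gamma_{\mathfrak{sl}_3(\C)}$. If $C^*_r(\Gamma)$ satisfies the K\"unneth formula, then every closed subgroup of $\SL_3(\C)$ satisfies the Baum--Connes conjecture with coefficients. This includes $\SL_3(\R)$ and $\SL_3(\Z)$.
\end{cor}

\begin{proof}
A complex semisimple Lie algebra of dimension less than $8$ is a sum of at most two copies of $\mathfrak{sl}_2(\C)$, so its automorphism group has the Haagerup property. By Theorem \ref{known} and the reduction in the previous proof, (S) holds for $\g=\mathfrak{sl}_3(\C)$. Thus $\Aut(\g)$ satisfies BC by Corollary \ref{step}. The map $\SL_3(\C)\to\Aut(\g)$ has finite kernel and open image, so Theorem \ref{known} finishes the proof.
\end{proof}

\end{document}
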